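\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage{hyperref}
\calclayout

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innerthm}{Theorem}
\newenvironment{introthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\sI}{{\mathsf I}}
\newcommand{\sL}{{\mathsf L}}
\newcommand{\sR}{{\mathsf R}}
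\newcommand{\sF}{{\mathsf F}}
\newcommand{\sH}{{\mathsf H}}
\newcommand{\lra}{\leftrightarrow}

\begin{document}

\title{The $p$-class field tower problem is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime. We prove that no algorithm decides whether the Hilbert $p$-class field tower of a given number field is finite. More precisely, from a Turing machine we compute a totally real field whose $p$-class field tower is finite if and only if the machine halts. As a consequence, the length of a finite tower admits no computable bound in terms of the discriminant. We also show that there are infinite $p$-class tower groups with no open Golod--Shafarevich subgroup, which disproves the virtual Golod--Shafarevich conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In this paper, we prove that deciding the finiteness of $p$-class field towers is exactly as hard as the halting problem. The same construction yields infinite towers in which the Golod--Shafarevich criterion fails at every finite level. All results are unconditional and hold for every prime $p$.

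\subsection{Class field towers}
Fix a prime $p$. The \emph{$p$-class field tower} of a number field $K$ is the sequence
\[
K=K_0\subseteq K_1\subseteq K_2\subseteq\cdots\,,
\]
where $K_{i+1}$ is the maximal abelian $p$-extension of $K_i$ which is unramified at all places, including the infinite ones. We write $K^{ur,p}$ for its union and $G_K^{ur,p}=\Gal(K^{ur,p}/K)$.

Golod and Shafarevich \cite{GS} discovered that the tower can be infinite. In the form given to it by Gasch\"utz and Vinberg, their theorem says that a pro-$p$-group with generator rank $d>0$ and relation rank $r\leq d^2/4$ is infinite. Relations of higher degree count for less in this criterion. Koch--Venkov \cite{KV} used this to prove infinitude for imaginary quadratic fields of $p$-class rank at least three, when $p$ is odd. In the other direction, Bush \cite{Bush} determined several finite towers with the method of Boston--Leedham-Green \cite{BL}, and Ozaki \cite{Ozaki} proved that every finite $p$-group occurs as some $G_K^{ur,p}$.

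None of this gives a procedure which, given $K$, decides whether the tower is finite. The lack of such a procedure is pointed out, for instance, by Benjamin--Lemmermeyer--Snyder \cite[Introduction]{BLS}. The work of Boston--Wang \cite{BW} on $\QQ(\sqrt{-5460})$ shows how difficult a single field can be.

One half of a procedure is clear: each $K_i$ is computable, so a finite tower is eventually recognized. The natural candidate for the other half is to test the Golod--Shafarevich criterion on larger and larger subfields of the tower. The expectation that this criterion accounts for every infinite tower is known as the \emph{virtual Golod--Shafarevich conjecture}; see Boston \cite{Boston} and the survey \cite{Hajir} for the conjectural picture of tame pro-$p$ Galois groups. We state a weak form, restricted to unramified extensions, in which generators and relations may be counted with their degrees (see Section \ref{sec:towers} for the definition).

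\begin{conj}\label{conj:vgs}
If $G_K^{ur,p}$ is infinite, then it has an open subgroup which is a Golod--Shafarevich group.
\end{conj}

\subsection{Computation in finite presentations}
Many properties of finitely presented objects are undecidable. Close to our setting are the results of Anick \cite{Anick} on Hilbert series of graded algebras and of Bridson--Wilton \cite{BrW} on the triviality of profinite completions.

The way in which we encode computations comes from the self-simulating cellular automata of G\'acs \cite{Gacs} and the fixed-point tile sets of Durand--Romashchenko--Shen \cite{DRS}. Hierarchical systems of word relations were used by Ivanov-Pogodaev--Kanel-Belov \cite{IK} to construct an infinite finitely presented nil semigroup. Also closely related is the construction in \cite{OAI} of a finitely presented nil algebra, and from it, through Steinberg relations, of an infinite finitely presented periodic group. We use none of these theorems, but we claim no novelty for self-simulation or for the use of Steinberg relations.

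Undecidability for presentations does not by itself pass to number fields. The Chebotarev theorem lets us prescribe the leading terms of most relations of a Galois group, but it leaves the higher terms uncontrolled, and changing these can make an infinite group finite. Our main task is to find leading terms for which finiteness is undecidable and does not depend on the higher terms.

\subsection{Overview of main results}
\subsubsection*{The decision problem}
A number field is given by the minimal polynomial of a primitive element. We say that a Turing machine halts if it halts on the empty input. Let $\QQ_\nu$ be the subfield of degree $p^\nu$ of the cyclotomic $\ZZ_p$-extension of $\QQ$.

\begin{introthm}{\ref{thm:main}}
For every prime $p$ there is an algorithm which, given a Turing machine $M$, computes a totally real number field $K_M$, cyclic of degree $p$ over some $\QQ_\nu$, such that the $p$-class field tower of $K_M$ is finite if and only if $M$ halts. In particular, finiteness of $p$-class field towers is undecidable.
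\end{introthm}

It follows that the length of a finite tower is not bounded by any computable function of the discriminant. It also follows that, if ZFC is consistent, some number field has an infinite tower whose infinitude cannot be proved in ZFC (Corollary \ref{cor:logic}). Our second result requires an additional argument, since the relation rank of an open subgroup need not be visible in any prescribed finite quotient.

\begin{introthm}{\ref{thm:vgs}}
Conjecture \ref{conj:vgs} is false for every prime $p$. There are infinitely many totally real number fields $K$ such that $G_K^{ur,p}$ is infinite and none of its open subgroups is a Golod--Shafarevich group.
\end{introthm}

\subsubsection*{Main results on presentations}
The proof has a group-theoretic step and an arithmetic step, which meet in the following notion. Let $W=\FF_p^d$, with standard basis $z_1,\dots,z_d$, and let $\lambda\colon W\to\FF_p$ be the sum of the coordinates. A \emph{commutation datum} $\cD$ of size $(d,m)$ is a list of pairs $(a_j,b_j)\in W^2$, for $1\leq j\leq m$, with $\lambda(a_j)=1$.

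Let $F$ be the free pro-$p$-group on $g_1,\dots,g_d$, and identify its Frattini quotient with $W$ by $g_i\mapsto z_i$. A pro-$p$-group is \emph{of type $\cD$} if it has a presentation
\begin{equation}\label{eq:type}
\big\langle\, g_1,\dots,g_d \ \big|\ g_i^p,\ [g_i,h_i]\ (1\leq i\leq d),\quad x_j^p,\ [x_j,y_j]\ (1\leq j\leq m)\,\big\rangle\,,
\end{equation}
where the $h_i\in F$ are arbitrary and $x_j,y_j\in F$ are arbitrary lifts of $a_j,b_j$.

\begin{introthm}{\ref{thm:group}}
From a Turing machine $M$ one can compute an integer $d$ and, for every $m$ with $d^2\leq m\leq pd^2$, a commutation datum $\cD$ of size $(d,m)$ with the following property. If $M$ halts, then every group of type $\cD$ is finite. Otherwise, every group of type $\cD$ is infinite.
\end{introthm}

We start from a quadratic algebra $C$ which is finite-dimensional exactly when $M$ halts, and form its Segre product $A$ with a free algebra on very many generators. The datum $\cD$ records commuting pairs of $5\times5$ matrices over $A$. When the relations \eqref{eq:type} are evaluated on such matrices, all but $d$ of them hold up to terms of degree at least three. These errors can be removed by imposing relations on the free factor alone, and that factor stays infinite-dimensional by the Golod--Shafarevich theorem. The factor $C$, which carries the computation, is untouched.

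The arithmetic step shows that commutation data are realized by class field towers. Put $m_\nu=p^\nu-1$ if $p$ is odd, and $m_\nu=2^\nu$ if $p=2$.

\begin{introthm}{\ref{thm:realize}}
From a commutation datum $\cD$ of size $(d,m_\nu)$ one can compute a totally real cyclic extension $K/\QQ_\nu$ of degree $p$ such that $\Gal(K^{ur,p}/\QQ_\nu)$ is of type $\cD$.
\end{introthm}

\subsection*{Roadmap}
Section \ref{sec:algebras} introduces the graded algebras that we need and shows that their Segre products survive additional relations. In Section \ref{sec:groups} we prove Theorem \ref{thm:group}. Section \ref{sec:fields}, which is independent of these two sections, contains the proof of Theorem \ref{thm:realize}. In Section \ref{sec:towers} we deduce the results on class field towers. The encoding of Turing machines is carried out in Appendix \ref{sec:simulation}; only its outcome, Proposition \ref{prop:system}, is used elsewhere.

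\section{Word systems and graded algebras}\label{sec:algebras}
A \emph{system} $\cS$ consists of a finite alphabet $\Sigma$, a proper subset of $\Sigma$ whose elements are called \emph{null}, and a symmetric relation $\lra$ on $\Sigma^2$. A \emph{move} replaces two consecutive letters $uv$ of a word by $u'v'$, where $uv\lra u'v'$. A word is \emph{dead} if some sequence of moves, possibly empty, turns it into a word containing a null letter. Otherwise it is \emph{alive}. A subword of consecutive letters of an alive word is alive. We let $\ell(\cS)\geq1$ be the supremum of the lengths of the alive words.

The following proposition is proved in Appendix \ref{sec:simulation}.

\begin{proposition}\label{prop:system}
From a Turing machine $M$ one can compute a system $\cS$ such that $\ell(\cS)<\infty$ if and only if $M$ halts.
\end{proposition}

The \emph{algebra of $\cS$} is the quotient $C=\bigoplus_{n\geq0}C_n$ of the free associative algebra $\FF_p\langle\Sigma\rangle$ by the null letters and the elements $uv-u'v'$ with $uv\lra u'v'$. The classes of alive words under moves form a basis of $C$. Thus $C$ is finite-dimensional if and only if $\ell(\cS)<\infty$. If $c\geq1$ is the number of non-null letters, then $\dim C_1=c$ and $\dim C_n\leq c^n$.

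For $\kappa\geq1$, let $\cS[\kappa]$ be the system with alphabet $\Sigma\times\{1,\dots,\kappa\}$, in which $(u,\alpha)$ is null when $u$ is null, and in which
\[
(u,\alpha)(v,\beta)\lra(u',\alpha)(v',\beta)\quad\text{whenever }uv\lra u'v'\,.
\]
Its algebra is the Segre product
\[
A=\bigoplus_{n\geq0}C_n\otimes P_n\,,
\]
where $P$ is the free associative algebra on $\kappa$ generators of degree one. Put $\widehat A=\prod_nA_n$. An element of $\widehat A$ has \emph{order at least $n$} if its components of degree less than $n$ vanish.

We use the Golod--Shafarevich theorem for graded algebras \cite{GS,Ershov} in the following form. If $B$ is a quotient of $P$ by homogeneous relations of degree at least two, with $r_n$ relations in degree $n$, and if $1-\kappa t+\sum_nr_nt^n<0$ for some $t\in(0,1)$, then $B$ is infinite-dimensional. The device of killing homogeneous components separately goes back to Golod \cite{Golod}.

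\begin{lemma}\label{lem:segre}
Suppose that $C$ is infinite-dimensional and that $\kappa\geq4c$. Consider $s_2$ elements of $\widehat A$ of order at least two and $s_3$ elements of order at least three. If
\[
\frac{8c^2s_2}{\kappa^2}+\frac{16c^3s_3}{\kappa^3}<1\,,
\]
then all these elements vanish in the completion of some infinite-dimensional graded quotient $A'$ of $A$.
\end{lemma}

\begin{proof}
Choose a basis of each $C_n$. The degree $n$ component of each given element then has at most $c^n$ coordinates, which lie in $P_n$. Let $B$ be the quotient of $P$ by all these coordinates, for all $n$. For $t=2/\kappa$ we have $ct\leq1/2$, and so
\[
1-\kappa t+s_2\sum_{n\geq2}(ct)^n+s_3\sum_{n\geq3}(ct)^n\leq-1+2s_2(ct)^2+2s_3(ct)^3<0\,.
\]
Hence $B$ is infinite-dimensional. Both $B$ and $C$ are generated in degree one, so $B_n$ and $C_n$ are non-zero for all $n$. We take $A'=\bigoplus_nC_n\otimes B_n$.
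\end{proof}

\section{Commutation data for pro-$p$-groups}\label{sec:groups}
To a commutation datum $\cD$ we attach the graded Lie algebra $\fL(\cD)$ over $\FF_p$, generated by $W$ in degree one, with the relations $[a_j,b_j]=0$.

\begin{lemma}\label{lem:finite}
If $\fL(\cD)$ is finite-dimensional, then every group $\Gamma$ of type $\cD$ is finite.
\end{lemma}

\begin{proof}
Let $\gamma_n\Gamma$ be the closed lower central series. By \eqref{eq:type} we have $\Gamma/\gamma_2\Gamma=W$. The Lie ring $\bigoplus_n\gamma_n\Gamma/\gamma_{n+1}\Gamma$ is generated by $W$, so it is an $\FF_p$-Lie algebra, and it satisfies $[a_j,b_j]=0$. It is therefore a quotient of $\fL(\cD)$. Hence $\gamma_n\Gamma$ has finite index and equals $\gamma_{n+1}\Gamma$ for some $n$. Since $\Gamma$ is pro-$p$, this subgroup is trivial.
\end{proof}

\subsection{The datum of a system}\label{subsec:datum}
Let $\cS$, $C$ and $c$ be as in Section \ref{sec:algebras}. Put $\kappa=10^6pc^5$ and let $A$ be the algebra of $\cS[\kappa]$. In this section, letters and words are those of $\cS[\kappa]$.

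Let $V$ be the space of $5\times5$ matrices with entries in $A_1$ and zero diagonal. We write $E_{ij}(f)$ for the matrix with $f$ in position $(i,j)$ and zeros elsewhere. Put $W=V\oplus\FF_p$, with projections $X\colon W\to V$ and $\lambda\colon W\to\FF_p$. As basis $z_1,\dots,z_d$ we take $z_1=(0,1)$ together with the elements $(E_{ij}(u),1)$, where $i\neq j$ and $u$ is a non-null letter. Then $\lambda$ is the sum of the coordinates, every $X(z_i)$ has square zero, and
\[
d=20c\kappa+1\leq21c\kappa\,.
\]
Call a pair $(a,b)\in W^2$ \emph{admissible} if
\[
\lambda(a)=1\,,\qquad X(a)^2=0\,,\qquad X(a)X(b)=X(b)X(a)\,,
\]
where the products are taken in $M_5(A)$. Choose admissible pairs whose classes $a\wedge b$ form a basis of the subspace of $\bigwedge^2W$ spanned by all admissible pairs. We have chosen fewer than $d^2$ pairs. Given $m$ with $d^2\leq m\leq pd^2$, we repeat one of them to obtain a commutation datum $\cD$ of size $(d,m)$. This is a finite computation in $A_1$ and $A_2$.

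In $\fL=\fL(\cD)$ we have $[a,b]=0$ for every admissible pair. In particular $z_1$ is central. Regarding $V$ as a subspace of $W$, it follows that
\begin{equation}\label{eq:commute}
[Y,Z]=0\text{ in }\fL\quad\text{whenever }Y,Z\in V\text{ and }Y^2=YZ=ZY=0\text{ in }M_5(A)\,.
\end{equation}

\subsection{Steinberg relations}
For a letter $u$, write $e_{ij}(u)$ for $E_{ij}(u)$ regarded as an element of $\fL$. We first recover the relations of the Steinberg Lie algebra \cite{KL}, by an induction on word length of the kind used for Steinberg groups in \cite{KM}.

\begin{lemma}\label{lem:steinberg}
One can define $e_{ij}(w)\in\fL$, for all $i\neq j$ and all non-empty words $w$, so that
\begin{align}
[e_{ij}(w),e_{jl}(w')]&=e_{il}(ww')&&\text{if $i,j,l$ are distinct,}\label{eq:st1}\\
[e_{ij}(w),e_{kl}(w')]&=0&&\text{if $j\neq k$ and $l\neq i$.}\label{eq:st2}
\end{align}
Moreover, $e_{ij}(w)=0$ if $w$ is dead.
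\end{lemma}

\begin{proof}
We use induction on the length $n$ of $ww'$. For $n=2$, relation \eqref{eq:st2} follows from \eqref{eq:commute}. Let $i,j,k,l$ be distinct and suppose that $uv=u'v'$ in $A$. Applying \eqref{eq:commute} to
\[
Y=E_{ij}(u)+E_{ik}(u')\,,\qquad Z=E_{jl}(v)-E_{kl}(v')\,,
\]
and discarding the cross terms by \eqref{eq:st2}, we find
\begin{equation}\label{eq:move}
[e_{ij}(u),e_{jl}(v)]=[e_{ik}(u'),e_{kl}(v')]\,.
\end{equation}
Taking $(u',v')=(u,v)$ shows that the left side does not depend on $j$. We use it to define $e_{il}(uv)$.

Now let $n\geq3$. To prove \eqref{eq:st2}, we may assume by antisymmetry that $w=w_1w_2$ with both factors non-empty. Choose $h\notin\{i,j,k,l\}$. Then $e_{ij}(w)=[e_{ih}(w_1),e_{hj}(w_2)]$, and both terms of this bracket commute with $e_{kl}(w')$ by induction.

To prove \eqref{eq:st1}, fix $i\neq l$ and a word of length $n$. Cut it after $s$ letters into non-empty words $w,w'$, and put $f(s,j)=[e_{ij}(w),e_{jl}(w')]$ for $j\notin\{i,l\}$. Two cuts $s<s'$ divide the word into $w_1w_2w_3$. For $j\neq k$, the elements $e_{ij}(w_1)$ and $e_{kl}(w_3)$ commute, so the Jacobi identity gives
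\[
f(s,j)=[e_{ij}(w_1),[e_{jk}(w_2),e_{kl}(w_3)]]=[[e_{ij}(w_1),e_{jk}(w_2)],e_{kl}(w_3)]=f(s',k)\,.
\]
There are at least two cuts and three choices of $j$, so all the $f(s,j)$ are equal. Their common value defines $e_{il}$ on the given word.

By \eqref{eq:st1} and \eqref{eq:move}, the element $e_{ij}(w)$ is unchanged by a move in $w$. By \eqref{eq:st1} it vanishes if $w$ contains a null letter. This proves the last claim.
\end{proof}

\begin{proposition}\label{prop:lie}
If $\ell(\cS)<\infty$, then $\fL$ is finite-dimensional.
\end{proposition}

\begin{proof}
Put $h_{ij}(w,w')=[e_{ij}(w),e_{ji}(w')]$. Let $\fL'$ be the span of all $e_{ij}(w)$, and let $\fL''$ be the span of $\fL'$, of $z_1$, and of all $h_{ij}(w,w')$. Only finitely many words are alive, so $\fL''$ is finite-dimensional. It contains $W$. To see that $\fL''=\fL$, it suffices to show that $\fL''$ is stable under brackets with each $e_{kl}(u)$. This is clear for $z_1$, and for $\fL'$ it follows from Lemma \ref{lem:steinberg}.

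Consider $h_{ij}(w,w')$. If $\{k,l\}\neq\{i,j\}$, expand $[h_{ij}(w,w'),e_{kl}(u)]$ by the Jacobi identity. The bracket of $e_{kl}(u)$ with $e_{ij}(w)$ or $e_{ji}(w')$ is either zero or, up to sign, an element $e_{rs}(w'')$ with an index outside $\{i,j\}$. A second such bracket therefore lies in $\fL'$.

For the case $\{k,l\}=\{i,j\}$, it is now enough to write $h_{ij}(w,w')$, modulo $\fL'$, as a combination of elements $h_{rs}$ with $\{r,s\}\neq\{i,j\}$. If $w=w_1w_2$ and $r\notin\{i,j\}$, the Jacobi identity gives
\[
h_{ij}(w_1w_2,w')=h_{ir}(w_1,w_2w')+h_{rj}(w_2,w'w_1)\,.
\]
By antisymmetry, this leaves only the case where $w=u$ and $w'=v$ are letters. Choose $r,s$ such that $i,j,r,s$ are distinct, and put
\[
\begin{split}
Y&=E_{ij}(u)+E_{is}(u)+E_{rj}(u)+E_{rs}(u)\,,\\
Z&=E_{ji}(v)-E_{jr}(v)-E_{si}(v)+E_{sr}(v)\,.
\end{split}
\]
Then $Y^2=YZ=ZY=0$, and \eqref{eq:commute} gives
\[
h_{ij}(u,v)-h_{is}(u,v)-h_{rj}(u,v)+h_{rs}(u,v)\in\fL'\,.\qedhere
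\]
\end{proof}

\subsection{An infinite quotient}
\begin{proposition}\label{prop:infinite}
If $\ell(\cS)=\infty$, then every group $\Gamma$ of type $\cD$ is infinite.
\end{proposition}

\begin{proof}
The matrices over $\widehat A$ with constant term $1$ form a pro-$p$-group. Let $\varphi$ be the homomorphism from $F$ to this group with $\varphi(g_i)=1+X(z_i)$. If $g\in F$ has image $a\in W$, then $\varphi(g)-1-X(a)$ has entries of order at least two.

We evaluate $\varphi(\rho)-1$ for the relators $\rho$ in \eqref{eq:type}.
\begin{itemize}
\item If $\rho=[g_i,h_i]$, the entries have order at least two.
\item If $\rho=[x_j,y_j]$, the term of degree two is $X(a_j)X(b_j)-X(b_j)X(a_j)=0$. So the entries have order at least three.
\item If $\rho=g^p$, where $g$ is one of the $g_i$ or $x_j$, then $\varphi(\rho)-1=(\varphi(g)-1)^p$. The linear term of $\varphi(g)$ has square zero, so the entries have order at least three, even when $p=2$.
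\end{itemize}
There are $s_2=25d$ entries of the first kind and $s_3=25(d+2m)\leq75pd^2$ entries of the other kinds. Since $d\leq21c\kappa$ and $\kappa=10^6pc^5$,
\[
\frac{8c^2s_2}{\kappa^2}+\frac{16c^3s_3}{\kappa^3}\leq\frac{4200\,c^3+529200\,pc^5}{\kappa}<1\,.
\]
By Lemma \ref{lem:segre}, there is an infinite-dimensional graded quotient $A'$ of $A$ such that $\varphi$ induces a homomorphism $\Gamma\to GL_5(\widehat{A'})$.

The image contains $1+E_{ij}(u)$ for every letter $u$ and all $i\neq j$. Taking commutators, it contains $1+E_{ij}(w)$ for every non-empty word $w$. There are words of every length which are non-zero in $A'$, so the image is infinite.
\end{proof}

\begin{theorem}\label{thm:group}
From a Turing machine $M$ one can compute an integer $d$ and, for every $m$ with $d^2\leq m\leq pd^2$, a commutation datum $\cD$ of size $(d,m)$ with the following property. If $M$ halts, then every group of type $\cD$ is finite. Otherwise, every group of type $\cD$ is infinite.
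\end{theorem}

\begin{proof}
Apply the construction of Subsection \ref{subsec:datum} to the system of Proposition \ref{prop:system}. If $M$ halts, use Proposition \ref{prop:lie} and Lemma \ref{lem:finite}. Otherwise, use Proposition \ref{prop:infinite}.
\end{proof}

\section{Commutation data for number fields}\label{sec:fields}
In this section we let $k=\QQ_\nu$ and $m=m_\nu$. The relations in \eqref{eq:type} will be tame local relations, as in Koch's presentations \cite[Chapter 11]{Koch}. The units of $k$ allow us to have many more ramified primes than generators. The use of a large base field as a source of units also appears in \cite{Ozaki,HMR}.

\subsection{Background on class field theory}
The field $k$ is totally real, and its class number is prime to $p$ by \cite{Iwasawa}. For a finite set $T$ of finite primes, let $E_T$ be the group of $T$-units, and put $E=E_\emptyset$. By Dirichlet's theorem, $\dim E/E^p=m$. Let $U_v$ be the group of local units if $v$ is finite, and let $U_v=k_v^\times$ if $v$ is real.

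By a \emph{character} we mean a continuous homomorphism to $\FF_p$. The group
\[
J_T=\prod_{v\in T}k_v^\times\times\prod_{v\notin T}U_v
\]
maps with kernel $E_T$ onto an open subgroup of the id\`ele class group, of index prime to $p$. Hence the reciprocity map gives an isomorphism
\begin{equation}\label{eq:cft}
\Hom(G_k,\FF_p)\cong\Hom(J_T/E_T,\FF_p)\,,
\end{equation}
where $G_k$ is the absolute Galois group. A character is unramified at $v$ exactly when it vanishes on $U_v$.

Call a finite prime $\q$ \emph{tame} if $N\q\equiv1\pmod p$. In that case $U_\q/U_\q^p$ has order $p$, and $k_\q^\times/k_\q^{\times p}$ has a basis consisting of a unit and a uniformizer.

\begin{lemma}\label{lem:chebotarev}
For every character $\eta$ of $E_T$, there are infinitely many tame primes $\q\notin T$ such that $\eta$ is the restriction of a non-zero character of $U_\q$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $p$th root of unity and put $k'=k(\zeta)$. Since $[k':k]$ is prime to $p$, the group $E_T/E_T^p$ injects into $k'^\times/k'^{\times p}$. By Kummer theory, some element of $\Gal(k'(E_T^{1/p})/k')$ multiplies $\alpha^{1/p}$ by $\zeta^{\eta(\alpha)}$ for all $\alpha\in E_T$. By the Chebotarev theorem, it is the Frobenius of infinitely many primes of $k'$ of degree one, not lying above $p$ or $T$. The prime $\q$ of $k$ below such a prime has the same residue field. So $\q$ is tame, and the $p$th power residue symbol gives the required character.
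\end{proof}

\subsection{Realization of a datum}
\begin{theorem}\label{thm:realize}
From a commutation datum $\cD$ of size $(d,m_\nu)$ one can compute a totally real cyclic extension $K/\QQ_\nu$ of degree $p$ such that $\Gal(K^{ur,p}/\QQ_\nu)$ is of type $\cD$.
\end{theorem}

\begin{proof}
We divide the proof into four steps.

(I) \emph{The ramified primes.} Applying Lemma \ref{lem:chebotarev} to a basis of $\Hom(E,\FF_p)$, choose distinct tame primes $\q_1,\dots,\q_m$ such that
\begin{equation}\label{eq:units}
E/E^p\xrightarrow{\ \sim\ }\prod_{j=1}^mU_{\q_j}/U_{\q_j}^p\,.
\end{equation}
For each $j$, fix a unit $\epsilon_j$ and a uniformizer $\varpi_j$ forming a basis of $k_{\q_j}^\times/k_{\q_j}^{\times p}$.

We now choose tame primes $\q'_i$ and characters $\chi_i$ of $G_k$, successively for $i=1,\dots,d$. Let $T=\{\q_1,\dots,\q_m\}$. Let $\psi_j$ be the character of $k_{\q_j}^\times$ whose values on $\epsilon_j$ and $\varpi_j$ are the $i$th coordinates of $a_j$ and $b_j$. By Lemma \ref{lem:chebotarev}, there are a tame prime $\q'_i$, different from all the previous primes, and a non-zero character $\psi'$ of $U_{\q'_i}$ such that $\psi'+\sum_j\psi_j$ vanishes on $E_T$. Let $\chi_i$ correspond to this sum under \eqref{eq:cft}.

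Put $S=T\cup\{\q'_1,\dots,\q'_d\}$ and $\chi=(\chi_1,\dots,\chi_d)\colon G_k\to W$. Then $\chi$ is unramified outside $S$, including at the real places. It sends $\epsilon_j$ to $a_j$ and $\varpi_j$ to $b_j$, and it maps the inertia group at $\q'_i$ onto $\FF_pz_i$.

(II) \emph{The field and its tower.} Let $K$ be the field cut out by $\lambda\circ\chi$. It is totally real, and $K/k$ is ramified exactly at $S$, because $\lambda(a_j)=\lambda(z_i)=1$.

Let $L$ be the maximal pro-$p$-extension of $k$ which is unramified outside $S$ and has ramification index at most $p$ at each prime of $S$. It exists because tame inertia groups are cyclic, so that this condition is preserved by composita. The extension $L/K$ is unramified. Conversely, $K^{ur,p}$ is a Galois pro-$p$-extension of $k$ satisfying the conditions which define $L$. Therefore $L=K^{ur,p}$. Put $\Gamma=\Gal(L/k)$.

By \eqref{eq:cft}, the characters of $\Gamma$ are the characters of $\prod_{\q\in S}U_\q/U_\q^p$ vanishing on $E$. By \eqref{eq:units}, they form a space of dimension $|S|-m=d$. Hence $\chi$ identifies the Frattini quotient of $\Gamma$ with $W$.

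Fix a prime of $L$ above each prime of $S$. At $\q_j$, choose a generator $x_j$ of inertia and a Frobenius lift $y_j$, with images $a_j$ and $b_j$ in $W$. At $\q'_i$, choose a generator $g_i$ of inertia with image $z_i$, and a Frobenius lift $h_i$. The $g_i$ define a surjection $F\to\Gamma$, and we lift $x_j,y_j,h_i$ to $F$. An inertia group of order $p$ is central in its pro-$p$ decomposition group. Thus the group $\widetilde\Gamma$ presented by \eqref{eq:type} surjects onto $\Gamma$.

(III) \emph{There are no further relations.} Suppose that $\widetilde\Gamma\to\Gamma$ is not injective. Then it factors through a quotient $\Gamma'$ of $\widetilde\Gamma$ which is a central extension
\begin{equation}\label{eq:central}
1\to\FF_p\to\Gamma'\to\Gamma\to1\,.
\end{equation}
This extension does not split, since $\Gamma'$ has $d$ generators whereas $\Gamma\times\FF_p$ needs $d+1$.

The map $G_k\to\Gamma$ lifts to $\Gamma'$ locally at every place. Outside $S$ it has an unramified lift. At $\q\in S$, the maximal pro-$p$ quotient of the local Galois group is $\langle\tau,\sigma\mid\sigma\tau\sigma^{-1}=\tau^{N\q}\rangle$. The relations \eqref{eq:type} allow us to send $(\tau,\sigma)$ to $(x_j,y_j)$ or $(g_i,h_i)$ in $\Gamma'$.

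The map $H^2(G_k,\FF_p)\to\prod_vH^2(G_{k_v},\FF_p)$ is injective, as one sees by restricting to $k(\zeta)$ and applying the Albert--Brauer--Hasse--Noether theorem. Hence there is a global lift $f\colon G_k\to\Gamma'$.

At $v\notin S$, the lift $f$ differs from an unramified lift by a character $\eta_v$ of $k_v^\times$. Almost all $\eta_v$ vanish on $U_v$, since the subgroup $\FF_p$ injects into a finite quotient of $\Gamma'$. By \eqref{eq:units}, we can add characters of the $U_{\q_j}$ to $\sum_{v\notin S}\eta_v|_{U_v}$ so that the sum vanishes on $E$. By \eqref{eq:cft}, the sum defines a character $\eta$ of $G_k$. After twisting $f$ by $-\eta$, we may assume that $f$ is unramified at all places outside $S$.

At $\q\in S$, the image of inertia under $f$ is cyclic. It lies in the subgroup generated by $\FF_p$ and one of the $x_j$ or $g_i$, which has exponent $p$. So it has order at most $p$. By the definition of $L$, the map $f$ factors through $\Gamma$. This splits \eqref{eq:central}, a contradiction.

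(IV) \emph{Effectivity.} The groups $E$ and $E_T$ are computable. Each prime in step (I) is subject to finitely many conditions on power residue symbols, so it is found by a search which terminates by Lemma \ref{lem:chebotarev}. Finally, $K$ is the class field of an explicit ray class character, and a defining polynomial can be computed \cite{Cohen}.
\end{proof}

\section{Class field towers}\label{sec:towers}
We now combine the two constructions. For a Turing machine $M$, let $d$ be as in Theorem \ref{thm:group} and let $\nu$ be minimal with $p^\nu>d^2$. Then $d^2\leq m_\nu\leq pd^2$. Let $\cD_M$ be the resulting datum of size $(d,m_\nu)$, and let $K_M$ be the field given by Theorem \ref{thm:realize}. We put $\Gamma_M=\Gal(K_M^{ur,p}/\QQ_\nu)$.

\subsection{Undecidability}
\begin{theorem}\label{thm:main}
For every prime $p$ there is an algorithm which, given a Turing machine $M$, computes a totally real number field $K_M$, cyclic of degree $p$ over some $\QQ_\nu$, such that the $p$-class field tower of $K_M$ is finite if and only if $M$ halts. In particular, finiteness of $p$-class field towers is undecidable.
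\end{theorem}

\begin{proof}
The group $\Gamma_M$ is of type $\cD_M$, so by Theorem \ref{thm:group} it is finite if and only if $M$ halts. It contains $G_{K_M}^{ur,p}$ with index $p$.
\end{proof}

\begin{corollary}\label{cor:logic}
Let $p$ be a prime.
\begin{enumerate}
\item The set of number fields with finite $p$-class field tower is a complete recursively enumerable set.
\item No computable function of the discriminant bounds the lengths of all finite $p$-class field towers.
\item If ZFC is consistent, there is a number field whose $p$-class field tower is infinite, although ZFC does not prove this.
\end{enumerate}
\end{corollary}

\begin{proof}
The layers of a tower are computable \cite{Cohen}, so the set in (1) is recursively enumerable. It is complete by Theorem \ref{thm:main}. A bound as in (2) would allow us to decide finiteness by computing finitely many layers.

If a tower is finite, then ZFC proves this by verifying a finite computation. So if ZFC is consistent, the fields whose towers it proves to be infinite form a recursively enumerable subset of the fields with infinite tower. By (1), the latter set is not recursively enumerable. This proves (3).
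\end{proof}

\begin{remark}
The degrees of the fields $K_M$ are unbounded, and Theorem \ref{thm:main} does not settle the decision problem in any fixed degree. Nor does it settle the problem for the full Hilbert class field tower, since we do not control class groups away from $p$.
\end{remark}

\subsection{Open Golod--Shafarevich subgroups}
For a finitely generated pro-$p$-group $G$, let $\m_G$ be the augmentation ideal of $\FF_p[[G]]$ and let $D_nG=G\cap(1+\m_G^n)$ be the Zassenhaus filtration.

Consider a finite pro-$p$-presentation with non-trivial relators, in which each generator $y$ is given a positive integer degree. Give the variable $y-1$ the same degree. The degree of a relator $\rho$ is the least degree of a monomial in the Magnus expansion of $\rho-1$. The presentation is \emph{Golod--Shafarevich} if
\[
1-\sum_yt^{\deg y}+\sum_\rho t^{\deg\rho}\leq0\quad\text{for some }t\in(0,1)\,,
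\]
and a \emph{Golod--Shafarevich group} is a group with such a presentation. This includes every group with generator rank $d\geq3$ and relation rank at most $d^2/4$. For a Golod--Shafarevich group $G$, the Golod--Shafarevich inequality \cite{Ershov,Koch} shows that the Hilbert series of $\FF_p[[G]]$, filtered by degree, diverges at some $t<1$. In particular, $\dim\FF_p[[G]]/\m_G^i$ is not bounded by a polynomial in $i$.

We will show that an open Golod--Shafarevich subgroup of $\Gamma_M$ gives a finite certificate that $M$ does not halt. Let $\cD$ be a commutation datum. Identify $\Lambda=\FF_p[[F]]$ with $\FF_p\langle\langle z_1,\dots,z_d\rangle\rangle$ by $g_i=1+z_i$, and put $r_j=a_jb_j-b_ja_j$. A \emph{certificate} for $\cD$ consists of:
\begin{itemize}
\item integers $n\geq1$ and $\delta\geq[F:D_nF]+2$, and a subgroup $F_1$ with $D_nF\subseteq F_1\subseteq F$;
\item a Golod--Shafarevich presentation of a pro-$p$-group $U'$, whose relators are finite words;
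\item a continuous surjection $\theta\colon F_1\to U'/D_\delta U'$, whose kernel contains the normal closure in $F$ of some elements $\rho_j$ with $\rho_j-1\equiv r_j\pmod{\m_F^3}$, for $1\leq j\leq m$.
\end{itemize}
These are finite data. The second condition is decided by Sturm's theorem. The third can be checked in a computable finite quotient of $F$, since $\ker\theta$ is open. Hence the set of data $\cD$ which have a certificate is recursively enumerable.

\begin{lemma}\label{lem:exists}
If a group $\Gamma$ of type $\cD$ has an open Golod--Shafarevich subgroup $U$, then $\cD$ has a certificate.
\end{lemma}

\begin{proof}
Let $F_1$ be the preimage of $U$ in $F$, and choose $n$ with $D_nF\subseteq F_1$. Fix a Golod--Shafarevich presentation of $U$, and choose $\delta\geq[F:D_nF]+2$ larger than the degrees of all its relators. Replace each relator by a finite word which agrees with it modulo the $\delta$th Zassenhaus subgroup of the free group. The degrees are unchanged, so we obtain a Golod--Shafarevich group $U'$ with $U'/D_\delta U'=U/D_\delta U$. Let $\theta$ be the natural map, and take $\rho_j=[x_j,y_j]$.
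\end{proof}

\begin{lemma}\label{lem:sound}
If $\cD$ has a certificate, then $\fL(\cD)$ is infinite-dimensional.
\end{lemma}

\begin{proof}
Put $F_0=D_nF$ and $s=[F:F_0]$. Let $R=\gr\Lambda=\FF_p\langle z_1,\dots,z_d\rangle$, and let $R'$ be the unital subalgebra generated by the initial forms of the elements $g-1$ with $g\in F_0$.

By the theorem of Jennings and Quillen \cite{Quillen}, $R$ is the restricted enveloping algebra of $\bigoplus_iD_iF/D_{i+1}F$. The initial forms above span the restricted ideal of elements of degree at least $n$. Hence $RR'_{>0}$ is a two-sided ideal, and $R/RR'_{>0}$ has dimension $s$. This quotient is generated in degree one, so it vanishes in degrees at least $s$. By induction on the degree,
\begin{equation}\label{eq:module}
R=R_{<s}\,R'\,.
\end{equation}

The group $F_1$ is free and $\delta\geq2$, so $\theta$ lifts to a surjection $F_1\to U'$. Let $N$ be its kernel. Then $\ker\theta=N\cdot D_\delta F_1$. For a closed subgroup $H\subseteq F$, let $I_H$ be the closed left ideal of $\Lambda$ generated by the $h-1$ with $h\in H$. Since $F_0$ normalizes $N$, the left ideal $\gr I_N$ of $R$ is also a right $R'$-module.

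Let $N_0$ be the normal closure of the $\rho_j$ in $F$. The ideal $I_{N_0}$ is two-sided and is contained in $I_N+\m_F^\delta$. So $(\rho_j-1)\mu\in I_N+\m_F^\delta$ for every monomial $\mu$. If $\deg\mu<s$, then $\deg(r_j\mu)<\delta$, and therefore $r_j\mu\in\gr I_N$. By \eqref{eq:module}, it follows that $\gr I_N$ contains the two-sided ideal generated by the $r_j$.

The quotient of $R$ by this two-sided ideal is the universal enveloping algebra of $\fL(\cD)$. Suppose that $\fL(\cD)$ is finite-dimensional. By the Poincar\'e--Birkhoff--Witt theorem, $\dim\Lambda/(I_N+\m_F^i)$ is then bounded by a polynomial in $i$.

Since $F/F_0$ has order $s$, we have $\m_F^s\subseteq I_{F_0}$. Since $F_0$ is normal, it follows that $\m_F^{si}\subseteq\Lambda\m_{F_0}^i\subseteq\Lambda\m_{F_1}^i$. As $\Lambda$ is a free right $\FF_p[[F_1]]$-module, we obtain
\[
[F:F_1]\cdot\dim\FF_p[[U']]/\m_{U'}^i=\dim\Lambda/(I_N+\Lambda\m_{F_1}^i)\leq\dim\Lambda/(I_N+\m_F^{si})\,.
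\]
The right side is bounded by a polynomial in $i$, which is impossible because $U'$ is a Golod--Shafarevich group.
\end{proof}

\begin{theorem}\label{thm:vgs}
Conjecture \ref{conj:vgs} is false for every prime $p$. There are infinitely many totally real number fields $K$ such that $G_K^{ur,p}$ is infinite and none of its open subgroups is a Golod--Shafarevich group.
\end{theorem}

\begin{proof}
Suppose that these fields form, up to isomorphism, a finite and possibly empty list. Consider the machines $M$ such that $\cD_M$ has a certificate or $K_M$ is on the list. They form a recursively enumerable set.

None of these machines halts. In the first case this follows from Lemma \ref{lem:sound} together with Propositions \ref{prop:system} and \ref{prop:lie}, and in the second case from Theorem \ref{thm:main}. Conversely, suppose that $M$ does not halt and that $K_M$ is not on the list. Then $G_{K_M}^{ur,p}$, and hence $\Gamma_M$, has an open Golod--Shafarevich subgroup. By Lemma \ref{lem:exists}, $\cD_M$ has a certificate.

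Thus the set of machines which do not halt is recursively enumerable, a contradiction.
\end{proof}

\appendix
\section{Self-simulation}\label{sec:simulation}
In this appendix we prove Proposition \ref{prop:system}. Following the fixed-point method of \cite{Gacs,DRS}, we construct a sequence of systems, each of which simulates the next. A system is \emph{binary of width $b$} if its alphabet is $\{0,1\}^b$ and its null letters are those beginning with $0$.

\subsection*{Programs}
Let $\cS'$ be a binary system of width $b$. Fix an integer $N\geq\max(b,2)$, a finite set $\Omega$ of symbols with a surjection $\beta\colon\Omega\to\{0,1\}$, and a finite set $Q$ of register values with a distinguished element $0$. A \emph{block} $(x_0,\dots,x_{N-1})\in\Omega^N$ \emph{represents} the letter $(\beta(x_0),\dots,\beta(x_{b-1}))$. A sequence of blocks thus represents a word of $\cS'$.

An \emph{instruction} consists of a cell $i\in\{0,\dots,2N-1\}$ and a permutation of $\Omega\times Q$. It acts on $\Omega^{2N}\times Q$ through the $i$th symbol and the register. A \emph{program} is a non-empty finite sequence of instructions, and we denote their composite by $\pi$. The program \emph{implements} $\cS'$ if the following hold.
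\begin{enumerate}
\item[(P1)] If $x\in\Omega^{2N}$ represents $w$, then $\pi(x,0)=(x',0)$, where $x'$ represents either $w$ or some $w'\lra w$.
\item[(P2)] If $w\lra w'$, then $\pi(x,0)=(x',0)$ for some $x$ and $x'$ representing $w$ and $w'$.
\end{enumerate}
Since $\pi$ is a permutation of a finite set, (P1) implies that $\pi^{-1}$ also preserves $\Omega^{2N}\times\{0\}$.

We let a head execute the program. For each instruction it makes the round trip
\[
2N-1,\ 2N-2,\ \dots,\ 1,\ 0,\ 1,\ \dots,\ 2N-1\,,
\]
and it applies the instruction on leaving the relevant cell for the first time in this trip. Let $\Pi$ be the total number of steps. For $\tau\in\ZZ/\Pi\ZZ$, step $\tau$ applies a permutation $\theta_\tau$ of $\Omega\times Q$ at a cell $i(\tau)$ and moves the head to $i(\tau+1)=i(\tau)\pm1$. We have $i(0)=2N-1$.

\subsection*{From a program to a system}
Consider the directed graph with vertices $o_j$, for $j\in\ZZ/N\ZZ$, and $l_i,r_i$, for $1\leq i\leq2N-1$. Put $l_0=r_{2N}=o_0$. For every $x\in\Omega$ there are arrows
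\begin{align*}
\sI_j(x)&\colon o_j\to o_{j+1}&&(j\in\ZZ/N\ZZ)\,,\\
\sL_i(x)&\colon l_i\to l_{i+1}&&(0\leq i\leq2N-2)\,,\\
\sR_i(x)&\colon r_i\to r_{i+1}&&(1\leq i\leq2N-1)\,,\\
\sF_i(x)&\colon l_i\to o_{i+1}&&(1\leq i\leq2N-2)\,,\\
\sH_{\tau,q}(x)&\colon l_{i(\tau)}\to r_{i(\tau)+1}&&(\tau\in\ZZ/\Pi\ZZ,\ q\in Q)\,.
\end{align*}
We also write $\sF_0=\sI_0$ and $\sF_{2N-1}=\sH_{0,0}$. The arrows $\sI_j$ are called \emph{idle}. Informally, a front $\sF$ reserves two adjacent blocks, after which a head $\sH$ runs the program on them. The arrows $\sL$ and $\sR$ mark reserved cells to its left and right.

Encode the arrows by distinct strings in $\{0,1\}^n$ beginning with $1$, for some $n$. Call a pair of letters \emph{forbidden} if it is not a path in the graph, or contains some $\sH_{0,q}(x)$ with $q\neq0$, or contains some $\sI_0(x)$ with $\beta(x)=0$. Let $\cS$ be the binary system of width $n$ with the following moves and their inverses.
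\begin{enumerate}
\item[(M1)] In a path of two idle arrows, the symbols may be changed freely, provided that $\beta(x)$ is preserved in each $\sI_j(x)$ with $0\leq j<b$.
\item[(M2)] $\sF_i(x)\,\sI_{i+1}(y)\lra\sL_i(x)\,\sF_{i+1}(y)$, for $0\leq i\leq2N-2$.
\item[(M3)] If $i=i(\tau)$ and $\theta_\tau(x,q)=(x',q')$, then
\begin{align*}
\sH_{\tau,q}(x)\,\sR_{i+1}(y)&\lra\sL_i(x')\,\sH_{\tau+1,q'}(y)&&\text{if }i(\tau+1)=i+1\,,\\
\sL_{i-1}(y)\,\sH_{\tau,q}(x)&\lra\sH_{\tau+1,q'}(y)\,\sR_i(x')&&\text{if }i(\tau+1)=i-1\,.
\end{align*}
\item[(M4)] Every forbidden pair is related to the pair $(0^n,0^n)$.
\end{enumerate}

\begin{lemma}\label{lem:simulate}
If the program implements $\cS'$, then
\[
N\,\ell(\cS')\leq\ell(\cS)\leq N\,(\ell(\cS')+6)\,.
\]
\end{lemma}

\begin{proof}
Call a path from $o_0$ to $o_0$ a \emph{loop}. Every arrow increases the index of the vertex by one modulo $N$, so a loop can visit $o_0$ only after a multiple of $N$ arrows. A loop decomposes uniquely into idle arrows and \emph{excursions}, which begin at $o_0$ and have one of the forms
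\[
\sL_0\cdots\sL_{i-1}\sF_i\quad(1\leq i\leq2N-2)\,,\qquad\sL_0\cdots\sL_{i-1}\sH_{\tau,q}\sR_{i+1}\cdots\sR_{2N-1}\quad(i=i(\tau))\,.
\]

An excursion of the second form carries an element of $\Omega^{2N}\times Q$. Taking $0\leq\tau<\Pi$ and undoing the first $\tau$ steps of the head gives its \emph{initial} symbols and register. For an excursion of the first form, the initial symbols are its own symbols and the initial register is $0$. A loop is \emph{regular} if all its initial registers are $0$. Replacing the symbols of every excursion by its initial symbols gives a sequence of blocks. The word of $\cS'$ which it represents is the \emph{reading} of the loop.

Moves (M1) and (M2) preserve regularity and the reading. So does (M3), except between the times $\Pi-1$ and $0$. There, the initial symbols and register change by $\pi^{\pm1}$. By (P1) and the remark following it, a regular loop stays regular, and its reading changes by at most one move of $\cS'$.

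A regular loop with alive reading contains no forbidden pair and no null letter, so (M4) does not apply to it in either direction. The set of such loops is therefore closed under moves, and all of them are alive. Every alive word of $\cS'$ is the reading of a loop of idle arrows. This proves the first inequality.

For the second, take an alive word of $\cS$ of length greater than $6N$. It is a path, and every path of length $3N$ visits $o_0$. Deleting at most $3N$ letters at each end leaves an alive loop. This loop is regular, since otherwise running a head backwards by (M3) would produce a forbidden pair. By (M3) and (M2), it can be moved to a loop of idle arrows with the same reading.

On a loop of idle arrows we can imitate any move $w\lra w'$ of the reading. Use (M1) to give the two blocks the symbols $x$ of (P2), reserve them by (M2), make a full cycle by (M3), and release them by (M2). If the reading were dead, we would thus reach a loop containing some $\sI_0(x)$ with $\beta(x)=0$, and hence a forbidden pair. So the reading is alive, and the loop has length at most $N\ell(\cS')$.
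\end{proof}

\subsection*{From a machine to a program}
Let $e$ be a deterministic Turing machine with a single one-way infinite tape. We arrange that it accepts by entering an accepting state at the leftmost cell and staying there. Machines are identified with their descriptions. Fix an encoding of tuples $(e,M,w,w')$ which lists $e$, $M$ and the bits of $w$ and $w'$ in order, with separators.

Put $t_b=2^{\lceil\sqrt b\rceil}$. Let $\cS(e,M,b)$ be the binary system of width $b$ in which $w\lra w'$ if and only if $e$ accepts both $(e,M,w,w')$ and $(e,M,w',w)$ within $t_b$ steps. Assuming that these inputs have length at most $t_b$, we construct a program implementing $\cS(e,M,b)$. It checks a computation table and then erases the result of the check, as in Bennett's reversible computation \cite{Bennett}.

Let $\Delta$ be the set of tape symbols of $e$, with or without a state attached. Put
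\[
N=(t_b+1)^2\,,\qquad\Omega=(\{0,1\}\times\Delta)^2\,,
\]
and let $\beta$ be the first bit. An element $x\in\Omega^{2N}$ has two tracks. The bits of each track spell a pair of letters, and the $\Delta$-entries in its first $N$ cells form a square table with $t_b+1$ rows. Let $w$ and $w'$ be the pairs on the two tracks. We call $x$ \emph{valid} if the first table is an accepting computation of $e$ on $(e,M,w,w')$ and the second is an accepting computation on $(e,M,w',w)$.

Validity is the conjunction of $N+1$ tests, each applied to both tracks. For each position in the top row, one test compares the entry with the initial configuration. For each other position, one test compares the entry with the at most three adjacent entries in the row above. The last test checks acceptance. Each test reads at most four cells, and validity is preserved when the tracks are exchanged.

Identify $\Omega$ with a cyclic group and put $Q=\Omega^4\times\ZZ/(N+2)\ZZ$. The last coordinate is a counter. The program has three parts.
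\begin{enumerate}
\item For each test, add the cells which it reads to the four $\Omega$-coordinates of the register. Add $1$ to the counter if the test fails on these coordinates. Then subtract the cells again.
\item For each of the $2N$ cells, exchange its two tracks if the counter is $0$.
\item Repeat the first part, subtracting from the counter instead of adding.
\end{enumerate}
Each of these operations is an instruction. Padding with identities, we use nine instructions for each test in the first and third parts.

Start from $(x,0)$. If $x$ is not valid, the counter is non-zero during the second part, and the result is $(x,0)$. If $x$ is valid, the counter stays at $0$, and the result is $(x',0)$, where $x'$ is $x$ with its tracks exchanged. This proves (P1) and (P2).

\subsection*{The fixed point}
\begin{proof}[Proof of Proposition \ref{prop:system}]
Apply the two constructions to $\cS(e,M,n+1)$. An arrow is specified by its kind, an index or a time, a symbol, and possibly a register value. Since $\Pi=O(N^2)$, these data take $O(\sqrt n+\log|e|)$ bits in binary. When $n$ is large enough, we encode the arrows in $\{0,1\}^n$ by prefixing $1$ and padding with zeros. Denote the resulting binary system by $\cS^*(e,M,n)$.

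The relation $\lra$ of $\cS^*(e,M,n)$ can be decided in time polynomial in $n+|e|+|M|$. Indeed, the position $i(\tau)$, the current instruction and the current test are found from $\tau$ by integer arithmetic. Evaluating a test requires only the transition table of $e$ or one specified symbol of its input. In particular, the machine $e$ is never run.

Hence there is a single polynomial-time machine $e_0$, of the kind fixed above, which behaves as follows on the input $(e,M,w,w')$, where $w,w'\in\{0,1\}^{2n}$:
\begin{itemize}
\item if $M$ halts within $n$ steps, it accepts;
\item otherwise, it accepts if and only if $\cS^*(e,M,n)$ is defined and $w\lra w'$ in this system.
\end{itemize}
The function $t_n$ grows faster than every polynomial. So from $M$ we can compute $n_0$ such that, for all $n\geq n_0$, the system $\cS^*(e_0,M,n)$ is defined and $e_0$ finishes within $t_n$ steps on all inputs $(e_0,M,w,w')$ as above.

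Put $\cS_n=\cS(e_0,M,n)$ for $n\geq n_0$. If $M$ halts within $n$ steps, then all pairs are related in $\cS_n$, so $\ell(\cS_n)=1$. Otherwise $\cS_n=\cS^*(e_0,M,n)$, and Lemma \ref{lem:simulate} gives
\begin{equation}\label{eq:levels}
N_n\,\ell(\cS_{n+1})\leq\ell(\cS_n)\leq N_n\,(\ell(\cS_{n+1})+6)
\end{equation}
for some integer $N_n\geq2$.

If $M$ never halts, the first inequality in \eqref{eq:levels} gives $\ell(\cS_{n_0})\geq2^{n-n_0}$ for every $n\geq n_0$, so $\ell(\cS_{n_0})=\infty$. If $M$ halts, let $n\geq n_0$ be minimal such that it halts within $n$ steps. Descending from $n$ with the second inequality gives $\ell(\cS_{n_0})<\infty$. The finite system $\cS_{n_0}$ is computable from $M$, and it is the system we need.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Anick} D. Anick, \emph{Diophantine equations, Hilbert series, and undecidable spaces}, Ann. of Math. \textbf{122} (1985), 87--112.

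\bibitem{BLS} E. Benjamin, F. Lemmermeyer and C. Snyder, \emph{Imaginary quadratic fields $k$ with $\mathrm{Cl}_2(k)\simeq(2,2^m)$ and rank $\mathrm{Cl}_2(k^1)=2$}, Pacific J. Math. \textbf{198} (2001), 15--31.

\bibitem{Bennett} C. H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. \textbf{17} (1973), 525--532.

\bibitem{Boston} N. Boston, \emph{Galois groups of tamely ramified $p$-extensions}, J. Th\'eor. Nombres Bordeaux \textbf{19} (2007), 59--70.

\bibitem{BL} N. Boston and C. Leedham-Green, \emph{Explicit computation of Galois $p$-groups unramified at $p$}, J. Algebra \textbf{256} (2002), 402--413.

\bibitem{BW} N. Boston and J. Wang, \emph{The $2$-class tower of $\QQ(\sqrt{-5460})$}, arXiv:1710.10681.

\bibitem{BrW} M. R. Bridson and H. Wilton, \emph{The triviality problem for profinite completions}, Invent. Math. \textbf{202} (2015), 839--874.

\bibitem{Bush} M. R. Bush, \emph{Computation of Galois groups associated to the $2$-class towers of some quadratic fields}, J. Number Theory \textbf{100} (2003), 313--325.

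\bibitem{Cohen} H. Cohen, \emph{Advanced topics in computational number theory}, Graduate Texts in Mathematics 193, Springer, 2000.

\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. \textbf{78} (2012), 731--764.

\bibitem{Ershov} M. Ershov, \emph{Golod--Shafarevich groups: a survey}, Internat. J. Algebra Comput. \textbf{22} (2012), 1230001.

\bibitem{Gacs} P. G\'acs, \emph{Reliable cellular automata with self-organization}, J. Statist. Phys. \textbf{103} (2001), 45--267.

\bibitem{Golod} E. S. Golod, \emph{On nil-algebras and finitely approximable $p$-groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 273--276.

\bibitem{GS} E. S. Golod and I. R. Shafarevich, \emph{On the class field tower}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 261--272.

\bibitem{Hajir} F. Hajir, \emph{Tame pro-$p$ Galois groups: a survey of recent work}, S\'emin. Congr. \textbf{11} (2005), 111--124.

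\bibitem{HMR} F. Hajir, C. Maire and R. Ramakrishna, \emph{On Ozaki's theorem realizing prescribed $p$-groups as $p$-class tower groups}, arXiv:2204.08408.

\bibitem{IK} I. Ivanov-Pogodaev and A. Kanel-Belov, \emph{Construction of infinite finitely presented nilsemigroup}, arXiv:1412.5221.

\bibitem{Iwasawa} K. Iwasawa, \emph{A note on class numbers of algebraic number fields}, Abh. Math. Sem. Univ. Hamburg \textbf{20} (1956), 257--258.

\bibitem{KL} C. Kassel and J.-L. Loday, \emph{Extensions centrales d'alg\`ebres de Lie}, Ann. Inst. Fourier \textbf{32} (1982), no.~4, 119--142.

\bibitem{Koch} H. Koch, \emph{Galois theory of $p$-extensions}, Springer Monographs in Mathematics, Springer, 2002.

\bibitem{KV} H. Koch and B. B. Venkov, \emph{\"Uber den $p$-Klassenk\"orperturm eines imagin\"ar-quadratischen Zahlk\"orpers}, Ast\'erisque \textbf{24--25} (1975), 57--67.

\bibitem{KM} S. Krsti\'c and J. McCool, \emph{Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra \textbf{141} (1999), 175--183.

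\bibitem{OAI} OpenAI, \emph{An infinite finitely presented periodic group}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{Ozaki} M. Ozaki, \emph{Construction of maximal unramified $p$-extensions with prescribed Galois groups}, Invent. Math. \textbf{183} (2011), 649--680.

\bibitem{Quillen} D. Quillen, \emph{On the associated graded ring of a group ring}, J. Algebra \textbf{10} (1968), 411--418.

\end{thebibliography}
\end{document}
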